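\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[Conformal dimension of CLE carpets]{Conformal loop ensembles with conformal dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L10; Secondary 60J67, 28A80.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\dimC}{\dim_{\mathcal{C}}}
\newcommand{\dimH}{\dim_{\mathcal{H}}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
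\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\kap}{\kappa}
\newcommand{\Sq}{\square}
\newcommand{\cB}{\overline{B}}

\begin{document}

\begin{abstract}
We show that for $8/3<\kap<4$ the conformal dimension of the $\CLE_\kap$
carpet is almost surely a constant, strictly between one and the Hausdorff
dimension. This constant is strictly decreasing in $\kap\in(8/3,4]$, and
tends to two as $\kap\to 8/3$. It follows that carpets with different
parameters, although homeomorphic, are almost surely not quasi-symmetric,
even locally.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Pansu's \emph{conformal dimension} $\dimC X$ of a metric space $X$ is the
infimum of the Hausdorff dimensions of the quasi-symmetric images of
$X$~\cite{Pan89}. It lies between the topological dimension and the Hausdorff
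dimension $\dimH X$. For the square Sierpi\'nski carpet both inequalities are
strict \cite{Pan89,KL04}, though the exact value is unknown.

The canonical random carpets come from the simple \emph{conformal loop
ensembles} $\CLE_\kap$, $8/3<\kap\le 4$, of Sheffield and
Werner~\cite{She09,SW12}. Such an ensemble is a conformally invariant random
collection of disjoint Jordan curves in the unit disc $\DD$, and its
\emph{carpet} $K$ is what remains of $\overline\DD$ when their interiors are
removed. Put
\[
 \alpha(\kap)=\frac{(3\kap-8)(8-\kap)}{32\kap},\qquad
 c(\kap)=\frac{(3\kap-8)(6-\kap)}{2\kap};
\]
the function $c$ is an increasing bijection from $(8/3,4]$ to $(0,1]$.
Almost surely $K$ is homeomorphic to the Sierpi\'nski carpet, and
$\dimH K=2-\alpha(\kap)$ \cite{SSW09,NW11}.

So the topology of $K$ does not see $\kap$, while its metric does. Does its
quasi-symmetry class see $\kap$? Can a quasi-symmetric change of metric lower
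the dimension of $K$, and can it lower it to one? As far as we know, only the
trivial bounds on $\dimC K$ have been available. In this paper we prove the
following.

\begin{thm}\label{thm-main}
For each $\kap\in(8/3,4]$ there is a number $Q(\kap)\ge1$ such that, almost
surely, the $\CLE_\kap$ carpet and all of its non-empty open subsets have
conformal dimension $Q(\kap)$. Moreover:
\begin{enumerate}
\item $Q$ is strictly decreasing. More precisely, if $\kap<\kap'$ and
$c(\kap'')=c(\kap')-c(\kap)$, then
\begin{equation}\label{eq-main}
 Q(\kap)\ \ge\ \Big(1+\frac{\alpha(\kap'')}{2-\alpha(\kap')}\Big)\,Q(\kap').
\end{equation}
\item $Q(\kap)\to2$ as $\kap\to8/3$.
\item $Q(\kap)<2-\alpha(\kap)$ for every $\kap$.
\end{enumerate}
\end{thm}

Taking $\kap'=4$ in \eqref{eq-main} gives the result of the title.

\begin{cor}\label{cor-one}
If $8/3<\kap<4$, then the $\CLE_\kap$ carpet almost surely satisfies
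$1<\dimC K<\dimH K$.
\end{cor}

For example, $\CLE_3$ is the scaling limit of the interfaces of the critical
Ising model \cite{BH19}, and we obtain
$\frac{37}{36}\le Q(3)<\frac{187}{96}$. Strict monotonicity answers the first
question above for all parameters.

\begin{cor}\label{cor-embed}
Let $K$ and $K'$ be $\CLE_\kap$ and $\CLE_{\kap'}$ carpets, coupled in any
way, where $8/3<\kap<\kap'\le4$. Almost surely, no non-empty open subset of
$K$ embeds quasi-symmetrically into $K'$.
\end{cor}

Several other random fractals have been studied from this point of view.
Rossi and Suomala showed that the dimension of fractal percolation can be
lowered quasi-symmetrically~\cite{RS21}; this is the closest precedent for
part (3). Binder, Hakobyan and Li showed that the dimension of the graph of
Brownian motion cannot be lowered~\cite{BHL25}. Miller and Tian showed that
the Brownian sphere and the Brownian tree have conformal dimension two and
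one, respectively~\cite{MT26a,MT26b}. In these last three examples the
conformal dimension equals one of its two trivial bounds.

\subsection*{Outline of proof}
Our starting point is the method of Mackay~\cite{Mac10}, who proved that a
complete, doubling, annularly linearly connected space has conformal dimension
greater than one. He unzips an arc into two at every scale, and arrives at a
Cantor set of arcs of which only a fraction $O(s^\sig)$ meet any ball of
radius $s$. A lemma of Pansu turns such a family into a lower bound.

His hypothesis says that there are no bottlenecks, uniformly in location and
scale. This is not available in a $\CLE$ carpet, where two loops can be
arbitrarily close compared with their size. We therefore keep the goal of his
construction, but let an independent random process do the unzipping.

\begin{thm}\label{thm-curves}
Suppose $c(\kap)+c(\kap'')=1$, $0<\sig<\alpha(\kap'')$ and $0<r<1$. There is
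$A>0$ such that, for almost every $\CLE_\kap$ carpet $K$, some probability
measure $\nu$ on the Jordan curves in $K\cap\DD$ satisfies
\[
 \nu\{J: J\cap B(z,s)\ne\emptyset\}\le As^\sig
 \quad\text{for all }|z|\le r,\ s>0 .
\]
\end{thm}

The carpet is cut out by a Poisson process of Brownian loops of intensity
$c(\kap)$, and curves survive as long as the intensity is at most one. So we
may add independent loops. They force the surviving curves to make random
detours at all scales, and $\nu$ is the law of one such curve given the
original carpet. This is done in Section~\ref{sec-unzip}. There we also show
that when $c(\kap)$ is small, explicit detours give a much larger family of
continua.

In Section~\ref{sec-below} we prove a form of Pansu's lemma in which the
curves may be replaced by arbitrary sets. Applied to a family of
$\CLE_{\kap'}$ carpets inside one $\CLE_\kap$ carpet, it gives
\eqref{eq-main}. Section~\ref{sec-above} builds the metrics needed for
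part (3) and for the passage from interior pieces of $K$ to the whole carpet.

Finally, we note what is left open. We do not compute $Q(\kap)$. Also, no
loops can be added when $\kap=4$, and we do not decide whether $Q(4)>1$.

\section{Background}\label{sec-back}

\subsection{Quasi-symmetric metrics}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A metric $d$ on $X\subset\CC$
is \emph{$\eta$-quasi-symmetric} if
$d(x,y)\le\eta(|x-y|/|x-z|)\,d(x,z)$ whenever $x\ne z$. Then
\begin{equation}\label{eq-qs}
 \frac{1}{2\eta(\diam E'/\diam E)}\le\frac{\diam_dE}{\diam_dE'}
 \le\eta\Big(\frac{2\diam E}{\diam E'}\Big)
\end{equation}
for bounded sets $E\subset E'\subset X$ of positive diameter
\cite[Proposition 10.8]{Hei01}. If $X$ is connected, one can take $\eta$ to be
$\eta_j(t)=j\max(t^j,t^{1/j})$ for some integer $j\ge1$
\cite[Chapter 11]{Hei01}.

We call $X$ \emph{$(\eta,p)$-thin} if it has an $\eta$-quasi-symmetric metric
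of Hausdorff dimension at most $p$. Thus $\dimC X$ is the infimum of those $p$
for which $X$ is $(\eta,p)$-thin for some $\eta$. It is monotone under
inclusion, and is at least one if $X$ contains a non-degenerate continuum.

Encode a continuous metric on a compact set by its graph, a compact subset of
$\CC^2\times\RR$. The conditions above are Borel conditions on the graph, so
the compact $(\eta,p)$-thin sets form an analytic family, as do the compact
sets with $\dimC X<p$. We complete all probability spaces, so that the
corresponding events are measurable.

\subsection{Loop soups and their carpets}
A loop \emph{surrounds} a set if the set lies in a bounded component of the
complement of the loop. The Brownian loop measure $\mu$ \cite{LW04} is
invariant under similarities of $\CC$. It gives finite mass to the loops that
meet a bounded set and have diameter in a compact subinterval of $(0,\infty)$.
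For some $R>1$, it gives positive mass to the loops in $B(0,R)$ that surround
$\cB(0,1)$.

The \emph{soup} of intensity $c$ in the plane is the Poisson process with
intensity $c\mu$, where $\mu$ is normalized so that the critical intensity is
one. Its loops that lie in $\DD$ form the soup $\CL$ in $\DD$. A
\emph{cluster} is the union of a maximal family of loops of $\CL$ joined by
finite chains of intersecting loops.

\begin{thm}[\cite{SW12}]\label{thm-sw}
If $c=c(\kap)$, the outer boundaries of the outermost clusters of $\CL$ form a
$\CLE_\kap$. These are disjoint, non-nested Jordan curves in $\DD$, only
finitely many have diameter greater than any $\eps>0$, and their law is
invariant under the conformal automorphisms of $\DD$.

Let $G\subset\overline\DD$ be a closed connected set containing $\partial\DD$.
Remove from $\DD$ the set $G$ and the $\CLE$ loops that meet it, with their
interiors. Given these loops, the loops in each remaining component are the
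conformal image of a $\CLE_\kap$ in $\DD$.
\end{thm}

By this description, adding loops to the soup can only shrink the carpet $K$,
and a set surrounded by a loop of $\CL$ is disjoint from $K$. We write
$K_r=K\cap\cB(0,r)$.

Schramm, Sheffield and Wilson \cite{SSW09} showed that the conformal radius at
$0$ of the $\CLE_\kap$ loop surrounding $0$ has finite moments of order
$-\sig$ for $0<\sig<\alpha(\kap)$. By conformal invariance and Koebe's
theorem, for such $\sig$ and $r<1$ there is $A$ with
\begin{equation}\label{eq-hit}
 \PP\big(K\cap B(z,s)\ne\emptyset\big)\le As^\sig
 \quad\text{for all }|z|\le r,\ s>0 .
\end{equation}
In particular $K$ has empty interior, so it is a Sierpi\'nski carpet by
Whyburn's theorem~\cite{Why58}. Hence $K$ is connected and locally connected,
and it meets every line or Jordan curve in a set that is nowhere dense in $K$.

\section{Unzipping with random loops}\label{sec-unzip}

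Suppose $c(\kap)+c(\kap'')=c(\kap')$, and let $\CL$ and $\CL''$ be independent
soups in $\DD$ of intensities $c(\kap)$ and $c(\kap'')$. Their union is a soup
of intensity $c(\kap')$. The three carpets satisfy
\begin{equation}\label{eq-couple}
 K'\subset K\cap K'',\qquad K''\text{ is independent of }K .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-curves}]
Take $\kap'=4$, and let $J\subset K'$ be the $\CLE_4$ loop surrounding $0$.
Fix $\CL$, and let $\nu$ be the law of $J$ as $\CL''$ varies. Then
$J\subset K$. If $J$ meets a ball, so does $K''$, and \eqref{eq-hit} for
$K''$ gives the bound.
\end{proof}

The exponent in Theorem~\ref{thm-curves} is less than $1/8$. For a sparse soup
we can do much better, by pushing all vertical lines around the loops at once,
one scale at a time. The result is recorded as the level sets of a function.
The obstacles are organized as in the argument of Chayes, Chayes and Durrett
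for fractal percolation~\cite{CCD88}.

\begin{lem}\label{lem-sparse}
Let $0<\sig<1$. If $c=c(\kap)$ is small enough, then with positive probability
there is a $\sig$-H\"older function $u$ on $[-1,1]^2$ which is constant on
each $\CLE$ loop and satisfies $|u(z)-\operatorname{Re}z|\le\frac14$.
\end{lem}

\begin{proof}
Fix an integer $M\ge100$ with $2/M\le M^{-\sig}$. The squares of level
$n\ge0$ are the half-open squares of the grid $M^{-n}\ZZ^2$. A loop of $\CL$
has level $n$ if its diameter is in $(M^{-n-1},M^{-n}]$, and its \emph{root}
is its lexicographically least point. The \emph{bad} squares are generated by
two rules: a square $S$ of level $n$ is bad if
\begin{enumerate}
\item[(a)] it contains the root of a loop of level $n$, or
\item[(b)] two bad squares of level $n+1$ have centres within $2M^{-n}$ of the
centre of $S$, and more than $10M^{-n-1}$ from each other.
\end{enumerate}
Let $\pi_k$ be the supremum over $S$ of the probability that $S$ is bad by a
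derivation of depth at most $k$. By induction, this event depends only on
loops rooted within $3M^{-n}$ of the centre of $S$. So the two events in (b)
are independent, and for some $b=b(M)<\infty$,
\[
 \pi_0\le bc,\qquad \pi_{k+1}\le bc+(5M)^4\pi_k^2 .
\]
If $4(5M)^4bc\le1$, then $\pi_k\le2bc$ for all $k$. Hence, for small $c$, with
positive probability no loop of $\CL$ has diameter greater than one and no
square of level zero meeting $\DD$ is bad. We work on this event.

Call a bad square \emph{final} if it has level at least one and its parent is
not bad. By (b), the centres of two final squares of level $n$ are either at
most $10M^{-n}$ or more than $M^{1-n}$ apart. Let $Z_n$ be a maximal set of
these centres with mutual distances greater than $10M^{-n}$, hence greater
than $M^{1-n}$. The largest bad square containing the root of a loop is final,
and its level is at most that of the loop. So every loop of $\CL$ lies in
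$B(z,12M^{-n})$ for some $n\ge1$ and $z\in Z_n$.

The discs $B(z,40M^{-n})$, $z\in Z_n$, are disjoint. Let $\phi_n:\CC\to\CC$ be
the identity outside them, and inside each let it act radially by
$t\mapsto\max(0,2t-40M^{-n})$. Then $\phi_n$ is $2$-Lipschitz, moves points by
at most $20M^{-n}$, and is constant on each $B(z,20M^{-n})$. As $M>2$, the
limits
\[
 \Phi_n=\lim_{k\to\infty}\phi_{n+1}\circ\cdots\circ\phi_k
\]
exist uniformly, and $\Phi_n$ moves points by at most $M^{-n}/4$. Put
$u=\operatorname{Re}\Phi_0$, and note that
$\Phi_0=\phi_1\circ\cdots\circ\phi_n\circ\Phi_n$.

If $|x-y|\le M^{-n}$, then $|u(x)-u(y)|\le\frac32(2/M)^n$, so $u$ is
$\sig$-H\"older on $[-1,1]^2$. Also $u$ is constant on $B(z,12M^{-n})$ for
$z\in Z_n$. It is therefore constant on each loop of $\CL$, on the closure of
each cluster, and on each $\CLE$ loop.
\end{proof}

\section{Estimating the conformal dimension from below}\label{sec-below}

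By a dyadic square we mean a closed dyadic square $S$ of side $\ell(S)\le1$.
Call $Y\subset\CC$ \emph{$D$-summable} if $\sum\ell(S)^D<\infty$, where the
sum is over all dyadic squares that meet $Y$.

The next lemma adapts Pansu's lemma, in the form given by Bourdon
\cite[Lemma 1.6]{Bou95} and used in \cite{Mac10}. Measuring a set by
intersecting it with an independent random set is also a familiar device; see,
for example,~\cite{Per96}.

\begin{lem}\label{lem-pansu}
Let $X\subset\CC$ be compact, $0<\sig<2$, and let $F$ be a random closed set
with $\PP(X\cap F\cap S\ne\emptyset)\le A\ell(S)^\sig$ for all dyadic squares
$S$. Almost surely the following hold.
\begin{enumerate}
\item $X\cap F$ is $D$-summable for every $D>2-\sig$.
\item For every $D>0$ and every $D$-summable $Y\subset X\cap F$,
\[
 \dimC X\ge(1+\sig/D)\dimC Y .
\]
\end{enumerate}
In particular, if $X\cap F$ contains a non-degenerate continuum with positive
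probability, then $\dimC X\ge2/(2-\sig)$.
\end{lem}

\begin{proof}
The sum in (1) has finite expectation, since $O(4^n)$ squares of side $2^{-n}$
meet $X$.

For (2), fix $p>\dimC X$ and an $\eta$-quasi-symmetric metric $d$ on $X$ of
dimension less than $p$. Write $\delta(S)=\diam_d(X\cap S)$. A set
$E\subset X$ with $0<\diam E\le1$ meets at most $16$ dyadic squares $S$ with
$\frac12\diam E<\ell(S)\le\diam E$, and each has
$\delta(S)\le2\eta(3)\diam_dE$ by \eqref{eq-qs}. A point lies in squares with
$\delta(S)$ arbitrarily small. So for each $k$ there is a set $\CS_k$ of
dyadic squares covering $X$ with $\sum_{S\in\CS_k}\delta(S)^p\le2^{-k}$. The
random variable
\[
 H_k=\sum_{S\in\CS_k,\ X\cap F\cap S\ne\emptyset}\delta(S)^p\,\ell(S)^{-\sig}
\]
has expectation at most $A2^{-k}$, so $H_k\to0$ almost surely.

On this event, let $Y\subset X\cap F$ be $D$-summable and put
$s=pD/(D+\sig)$. H\"older's inequality gives
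\[
 \sum_{S\in\CS_k,\ S\cap Y\ne\emptyset}\delta(S)^s
 \le H_k^{\frac{D}{D+\sig}}
 \Big(\sum_{S\cap Y\ne\emptyset}\ell(S)^D\Big)^{\frac{\sig}{D+\sig}}
 \longrightarrow0 .
\]
Thus $\dimC Y\le\dimH(Y,d)\le s$. Now let $p$ decrease to $\dimC X$ along a
sequence. The last claim follows from (1) and (2).
\end{proof}

To see that the conformal dimension is not random, we show that anything which
can happen in $K$ happens everywhere in $K$.

\begin{lem}\label{lem-copies}
Let $r<1$, and let $\CA$ be a universally measurable family of compact subsets
of $\cB(0,r)$ with $\PP(K_r\in\CA)>0$. Almost surely, every non-empty open
subset of $K$ contains $\phi(Y)$ for some $Y\in\CA$ and some univalent
$\phi:\DD\to\CC$.
\end{lem}

\begin{proof}
After shrinking $\CA$, we may assume that it is Borel, and that
$\eps=\PP(K_r\in\CA)>0$. Fix an open disc $B$ with rational centre and radius,
and let $E$ be the (analytic) event that $K\cap\cB$ contains a set $\phi(Y)$
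as above. It suffices to show that $E$ holds almost surely on
$\{K\cap B\ne\emptyset\}$.

Let $G_n$ be the union of $\partial\DD$ and the grid lines of $2^{-n}\ZZ^2$
inside $\DD$. Let $\CF_n$ be generated by the $\CLE$ loops that meet $G_n$,
and let $\Omega_n$ be the open set left in Theorem~\ref{thm-sw} when $G=G_n$.
By that theorem, $\PP(E\mid\CF_n)\ge\eps$ whenever some component of
$\Omega_n$ lies in $B$.

If $K$ meets $B$, then by Baire's theorem some point of $K\cap B$ lies on no
$\CLE$ loop and in no $G_n$. This point belongs to every $\Omega_n$, and its
component lies in $B$ for large $n$. Every loop meets some $G_n$, so
$\PP(E\mid\CF_n)\to1_E$ almost surely by L\'evy's zero-one law. The lemma
follows.
\end{proof}

\begin{defn}
Let $Q(\kap)=\sup_{r<1}\esssup\dimC K_r$, where $K$ is a $\CLE_\kap$ carpet.
\end{defn}

Since $K_r$ contains a loop for $r$ close to one, $1\le Q(\kap)\le2$.

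\begin{prop}\label{prop-below}
Almost surely, every non-empty open subset of $K$ has conformal dimension at
least $Q(\kap)$. The function $Q$ satisfies parts (1) and (2) of
Theorem~\ref{thm-main}.
\end{prop}

\begin{proof}
For $q<Q(\kap)$ and suitable $r$, apply Lemma~\ref{lem-copies} to the family
$\{Y:\dimC Y>q\}$. A univalent map on $\DD$ is bi-Lipschitz on $\cB(0,r)$, so
the first claim follows.

For (1), use the coupling \eqref{eq-couple}, and fix $r<1$,
$0<\sig<\alpha(\kap'')$ and $D>2-\alpha(\kap')$. By \eqref{eq-hit} and
Lemma~\ref{lem-pansu}(1), $K'_r$ is almost surely $D$-summable. Condition on
$\CL$, and apply Lemma~\ref{lem-pansu}(2) with $X=K_r$, $F=K''$ and $Y=K'_r$.
We find that almost surely
\[
 (1+\sig/D)\dimC K'_r\le\dimC K_r\le Q(\kap).
\]
Taking the supremum over $r$, and letting $\sig$ and $D$ tend to their bounds,
gives \eqref{eq-main}.

For (2), fix $\sig<1$, take $\kap$ close to $8/3$, and fix a carpet with a
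function $u$ as in Lemma~\ref{lem-sparse}. Let $F=u^{-1}(t)$, where $t$ is
uniform in $(-\frac14,\frac14)$. The probability that $F$ meets a square $S$
is at most twice the oscillation of $u$ on $S$, and so is $O(\ell(S)^\sig)$.

As $u<t$ on the left side of $[-1,1]^2$ and $u>t$ on the right side, $F$
contains a continuum $J$ joining the top to the bottom. For all but countably
many $t$, $J$ meets no $\CLE$ loop. Since $J\not\subset\DD$, it then meets no
interior of a loop, so $J\cap\overline\DD\subset K$. Now $J$ meets the real
segment $[-\frac12,\frac12]$, so it has a non-degenerate subcontinuum in
$K_{3/4}$. Lemma~\ref{lem-pansu} gives $\dimC K_{3/4}\ge2/(2-\sig)$. This
holds with positive probability, and so $Q(\kap)\ge2/(2-\sig)$.
\end{proof}

\section{Estimating the conformal dimension from above}\label{sec-above}

\subsection{Metrics from weights}
We need a way to change the metric scale by scale. The construction belongs to
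the line of work of Keith--Laakso \cite{KL04} and Carrasco Piaggio
\cite{Car13}; we give a direct proof of the planar version that we use.

Let $\|\cdot\|$ be the maximum norm on $\CC=\RR^2$, and
$\Sq(x,s)=\{y:\|y-x\|\le s\}$. Fix an integer $M\ge40$ and $0<\theta\le2/M$.
Let $V_n=M^{-n}\ZZ^2$. Two vertices of $V_n$ are \emph{neighbours} if they are
at distance $M^{-n}$ in this norm, and an \emph{$n$-path} is a sequence of
successive neighbours. Given a positive function $\rho$ on vertices, the
\emph{$\rho$-length} of a path $y_0,\dots,y_k$ is
$\sum_i\min(\rho(y_i),\rho(y_{i+1}))$.

Any $(n+1)$-path $\gamma$ from $a$ to $b$ can be \emph{coarsened} as follows.
Choose $v_0\in V_n\cap\Sq(a,M^{-n}/2)$. Follow $\gamma$ until it first reaches
the boundary of $\Sq(v_0,M^{-n})$, choose a neighbour $v_1$ of $v_0$ within
$M^{-n}/2$ of that point, and repeat. We obtain an $n$-path $v_0,\dots,v_k$
with $\|v_k-b\|<M^{-n}$, and successive subpaths
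$\gamma_0,\dots,\gamma_{k-1}$ of $\gamma$. Each $\gamma_i$ runs inside
$\Sq(v_i,M^{-n})$, from $\Sq(v_i,M^{-n}/2)$ to the boundary.

\begin{defn}
A \emph{crossing} at $v\in V_n$ is an $(n+1)$-path in $\Sq(v,M^{-n})$ whose
endpoints $a,b$ satisfy $\|a-b\|\ge M^{-n}/2$. A \emph{weight} at $v$ is a
function $\rho_v:V_{n+1}\cap\Sq(v,M^{-n})\to[\theta,\frac12]$ that gives each
crossing length at least one. We extend $\rho_v$ by $\theta$ to the other
vertices of $\Sq(v,2M^{-n})$, and by zero to the rest of $V_{n+1}$.
\end{defn}

Here $v$ is always understood together with its level $n$. The constant $2/M$
is a weight; call it the \emph{default} weight. Given a weight at every vertex
of every level, put $w_0=1$ and
\[
 w_{n+1}(y)=\max_{v\in V_n}w_n(v)\rho_v(y),\qquad
 W_n(x)=\max_{v\in V_n\cap\Sq(x,3M^{-n})}w_n(v).
\]
We will often use that
\begin{equation}\label{eq-near}
 y\in\Sq(x,3M^{-n-1}),\ \rho_v(y)>0\quad\Longrightarrow\quad
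 v\in\Sq(x,3M^{-n}).
\end{equation}

\begin{lem}\label{lem-metric}
There are a quasi-symmetric metric $d$ on $\overline\DD$ and $C=C(M,\theta)$
such that $C^{-1}W_n(x)\le d(x,x')\le CW_n(x)$ whenever
$2M^{-n-1}<\|x-x'\|\le2M^{-n}$.
\end{lem}

\begin{proof}
We first show by induction that $w_n(v')\ge\theta w_n(v)$ for neighbours
$v,v'$. Let $y,y'\in V_{n+1}$ be neighbours, with
$w_{n+1}(y)=w_n(v)\rho_v(y)$. If $\rho_v(y')>0$, then
$w_{n+1}(y')\ge\theta w_n(v)\ge\theta w_{n+1}(y)$. Otherwise
$\rho_v(y)=\theta$, and $\rho_{v'}(y')>0$ for a neighbour $v'$ of $v$, so
$w_{n+1}(y')\ge\theta^2w_n(v)=\theta w_{n+1}(y)$.

Hence $w_n\ge\theta^6W_n(x)$ on $V_n\cap\Sq(x,3M^{-n})$. With \eqref{eq-near},
this gives
\begin{equation}\label{eq-W}
 \theta^7W_n(x)\le W_{n+1}(x)\le\tfrac12W_n(x).
\end{equation}

Call a function \emph{$n$-Lipschitz} if on $V_n$ it is $1$-Lipschitz for the
path metric given by $w_n$-length. Such a function $f$ on $V_n$ extends to an
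$(n+1)$-Lipschitz function, as follows. Let $Y\supset V_n$ be the set of
$y\in V_{n+1}$ for which $f$ is constant on $\{v\in V_n:\|v-y\|<M^{-n}\}$, and
let $f(y)$ be that constant. If $\gamma$ joins $a,b\in Y$, then coarsening
gives
\[
 |f(a)-f(b)|=|f(v_0)-f(v_k)|\le\sum_{i<k}w_n(v_i).
\]
This is at most the $w_{n+1}$-length of $\gamma$, since $\gamma_i$ is a
crossing at $v_i$ and $w_{n+1}\ge w_n(v_i)\rho_{v_i}$. So $f$ is $1$-Lipschitz
on $Y$, and McShane's theorem extends it to $V_{n+1}$. If $f$ is constant on
the corners of a closed cell of the grid $V_n$, then the extension is constant
on all vertices in that cell.

Let $\CF$ be the set of functions on $\bigcup_nV_n$ that are $n$-Lipschitz for
all $n$. For $x\in\CC$, let $x_n\in V_n$ be obtained by rounding each
coordinate to a nearest value. Then $x_n$ and $x_{n+1}$ are joined by an
$(n+1)$-path in $\Sq(x,M^{-n}/2)$ with at most $M$ edges, on which
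$w_{n+1}\le W_n(x)$. So by \eqref{eq-W}, for $f\in\CF$ the limit
$f(x)=\lim f(x_n)$ exists, and $|f(x)-f(x_n)|\le2MW_n(x)$. Define
\[
 d(x,x')=\sup_{f\in\CF}|f(x)-f(x')|.
\]

Let $2M^{-n-1}<\|x-x'\|\le2M^{-n}$. Then $|f(x_n)-f(x'_n)|\le3W_n(x)$ and
$W_n(x')\le\theta^{-6}W_n(x)$, which gives the upper bound. For the lower
bound, take closed cells of $V_{n+1}$ containing $x$ and $x'$; they are
disjoint. Let $f$ equal $h=\theta^6W_{n+1}(x)$ at the corners of the first,
and zero on the rest of $V_{n+1}$. For $j\le n+1$, an edge of level $j$ on
which $f$ is not constant lies in $\Sq(x,2M^{-j})$, and so has length at least
$\theta^6W_j(x)\ge h$. Thus $f$ is $j$-Lipschitz for $j\le n+1$. Extending
repeatedly, we get $f\in\CF$ with $f(x)=h$ and $f(x')=0$. So
$d(x,x')\ge\theta^{13}W_n(x)$.

These two bounds and \eqref{eq-W} show that $d$ is a quasi-symmetric metric.
\end{proof}

In both applications we let the holes of $K$ absorb length. Call $y\in V_n$
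\emph{far} if $\Sq(y,5M^{-n})\cap K=\emptyset$, and \emph{free} if it is
within two steps of a far vertex. If $\rho_v=\frac12$ at the free vertices,
then every crossing through a far vertex has length at least one. This costs
nothing on $K$: for $x\in K$, no vertex of $V_n\cap\Sq(x,3M^{-n})$ is free.

\subsection{Joining local metrics}

\begin{prop}\label{prop-whole}
Almost surely $\dimC K\le Q(\kap)$.
\end{prop}

\begin{proof}
Fix $p>Q(\kap)$. We claim that, for some $j$, $K_{1/2}$ is almost surely
$(\eta_j,p)$-thin. By Koebe's distortion theorem, there is a universal $L_0$
such that every univalent map on $\DD$ distorts ratios of distances in
$\cB(0,\frac12)$ by a factor of at most $L_0$. By local connectedness,
$K\cap\DD$ contains a continuum $Z$ with non-empty interior in $K$. Almost
surely $\dimC Z<p$, so $Z$ is $(\eta_i,p)$-thin for some $i$. Choose $j$ with
$\eta_i(L_0t)\le\eta_j(t)$ for all $t$. Then every $Y\subset\cB(0,\frac12)$
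which has a univalent image $\phi(Y)\subset Z$ is $(\eta_j,p)$-thin. If the
claim failed for every $j$, this would contradict Lemma~\ref{lem-copies}.

Put $\eta(t)=\eta_j(L_0t)$, and apply the claim to countably many M\"obius
images of $K$. Almost surely, every point of $\DD$ has a neighbourhood that
meets $K$ in an $(\eta,p)$-thin set. Let $T_1,T_2,\dots$ be the maximal dyadic
squares in $\DD$ such that $K\cap T_i$ is $(\eta,p)$-thin, and let $d_i$ be
corresponding metrics. These squares cover $\DD$ and have disjoint interiors.

Put $A=2\eta(120)$ and fix $\eps\in(0,1)$. Choose $M$ so large that
$\xi=\eta(12/M)$ satisfies $2A\le\xi^{-\eps}$, and that
$\log M/\log(M/2)\le p$. Let $\theta=\min(2/M,1/(2\eta(6M)))$. Call
$v\in V_n$ \emph{inner} if it is not far and $\Sq(v,10M^{-n})$ lies in the
interior of some $T_i$. In that case set
\[
 \delta_n(v)=\diam_{d_i}\big(K\cap\Sq(v,10M^{-n})\big).
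\]
As $K$ is connected, the Euclidean diameter of this set is between $5M^{-n}$
and $30M^{-n}$. If $v$ is inner and $y\in V_{n+1}\cap\Sq(v,2M^{-n})$ is not
far, then $y$ is inner, and \eqref{eq-qs} gives
\begin{equation}\label{eq-ratio}
 \theta\le\delta_{n+1}(y)/\delta_n(v)\le\xi\le1/(2A).
\end{equation}

At an inner vertex $v$, let $\rho_v(y)=\frac12$ if $y$ is free, and
$\rho_v(y)=A\delta_{n+1}(y)/\delta_n(v)$ otherwise. To see that this is a
weight, consider a crossing $y_0,\dots,y_k$ with no far vertex, and pick
$z_l\in K\cap\Sq(y_l,5M^{-n-1})$. Then $d_i(z_l,z_{l+1})$ is at most both
$\delta_{n+1}(y_l)$ and $\delta_{n+1}(y_{l+1})$. So the crossing has length at
least $A\,d_i(z_0,z_k)/\delta_n(v)$. This is at least one by \eqref{eq-qs},
as $|z_0-z_k|\ge M^{-n}/4$. Use the default weight at all other vertices, and
let $d$ be given by Lemma~\ref{lem-metric}.

Let $G=\partial\DD\cup\bigcup_i\partial T_i$. If $x\in G$, no vertex of
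$V_n\cap\Sq(x,3M^{-n})$ is inner, so $W_n(x)\le(2/M)^n$. Since $\dimH G=1$, we
get $\dimH(G,d)\le\log M/\log(M/2)\le p$.

Now let $E$ be a compact subset of $K\cap\operatorname{int}T_i$. For large $n$
and $x\in E$, every $v\in V_n\cap\Sq(x,3M^{-n})$ is inner and not free. By
\eqref{eq-near}, \eqref{eq-ratio} and induction on $n$, these vertices satisfy
\[
 w_n(v)\le CA^n\delta_n(v),\qquad\delta_n(v)\le C\xi^n,
\]
with $C$ independent of $n$ and $x\in E$. As $A\le\xi^{-\eps}$, it follows
that $w_n(v)\le C'\delta_n(v)^{1-\eps}$. If $x'\in E$ and
$2M^{-n-1}<\|x-x'\|\le2M^{-n}$, then $\delta_n(v)\le2\eta(15M)d_i(x,x')$ by
\eqref{eq-qs}. Thus $d\le C''d_i^{1-\eps}$ on $E$, and
$\dimH(E,d)\le p/(1-\eps)$.

Since $K$ is covered by $G$ and countably many such sets $E$, we have
$\dimC K\le p/(1-\eps)$. Let $\eps\to0$ and $p\to Q(\kap)$.
\end{proof}

\subsection{Lowering the dimension}
It remains to prove part (3) of Theorem~\ref{thm-main}. The point is that
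paths in $K$ are much longer than straight lines, so that $K$ can be given
less than the default weight. We work with the soup in the plane, whose loops
in $\DD$ define $K$. The first step is a simple case of the argument of
Aizenman and Burchard on straight runs~\cite{AB99}.

\begin{lem}\label{lem-rect}
Almost surely, every non-constant rectifiable path in $\CC$ contains a point
surrounded by a loop of the soup of diameter at most one.
\end{lem}

\begin{proof}
Call $\cB(z,s)$ \emph{blocked} if a loop in $B(z,Rs)$ surrounds it. This has a
probability $b>0$ independent of $z$ and $s$. Fix a large integer $m\ge6R$. A
\emph{$k$-run} is a segment with endpoints in $m^{-k-1}\ZZ^2$, of length at
least $m^{-k}/2$, such that no disc of radius $3m^{-k-1}$ centred on it is
blocked. Each such segment carries at least $m/(12R)$ discs that are blocked
independently. So the probability that a given ball $B(z,4m^{-k})$ contains a
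$k$-run is at most
\[
 (9m)^4(1-b)^{m/(12R)}\le m^{-3}.
\]
This event depends only on loops with diameter in $(m^{-k-1},m^{-k}]$, so
these events are independent for different $k$.

Fix $k_0\ge0$ and a bounded region. The probability that, for some
$z\in m^{-n}\ZZ^2$ in the region, $B(z,4m^{-k})$ contains a $k$-run for all
$k_0\le k<n$ is $O(m^{2n}m^{-3(n-k_0)})$, which tends to zero. Hence almost
surely there is no $x$ such that $B(x,2m^{-k})$ contains a $k$-run for all
large $k$.

A non-constant rectifiable path, parametrized by length, has non-zero
derivative at some point $x$. Take the tangent segment of length $m^{-k}$ from
$x$, and round its endpoints to $m^{-k-1}\ZZ^2$. For large $k$, every point of
the resulting segment is within $2m^{-k-1}$ of the path. If the path violated
the lemma, these segments would be $k$-runs.
\end{proof}

Suppose $M=LN$ for integers $L,N\ge2$. Call $y\in V_{n+1}$ \emph{covered} if
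$\Sq(y,5M^{-n-1})$ is surrounded by a loop of diameter at most $M^{-n}/L$.
Call $v\in V_n$ \emph{short} if some crossing at $v$ has fewer than $8M$ edges
and no covered vertex. This event depends only on loops with diameter in
$(M^{-n-1},M^{-n}]$.

\begin{lem}\label{lem-short}
We can choose $L$ and $N$ so that $M\ge40$ and each vertex is short with
probability at most $M^{-6}$.
\end{lem}

\begin{proof}
Translate and rescale so that $v=0$ and $V_{n+1}=N^{-1}\ZZ^2$. Then crossings
lie in $\Sq(0,L)$, and the covering loops have diameter at most one. For
$z\in\ZZ^2$, let $E_N(z)$ be the event that some path in
$N^{-1}\ZZ^2\cap\Sq(z,1)$ joins $\Sq(z,\frac12)$ to the boundary with at most
$64N$ edges and no covered vertex. It depends only on loops in $\Sq(z,2)$.

If $E_N(0)$ occurs for infinitely many $N$, the Arzel\`a--Ascoli theorem gives
a limit path that violates Lemma~\ref{lem-rect}. So $\PP(E_N(0))\to0$. Fix $N$
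with $\PP(E_N(0))\le4^{-200}$, and let $L$ be a large multiple of $200$.

Suppose $0$ is short, and coarsen the crossing to a path $z_0,\dots,z_k$ in
$\ZZ^2$. Then $\|z_k-z_0\|\ge L/4$. By erasing loops we find a self-avoiding
path starting at $z_0$, with $L/4$ vertices, all among $z_0,\dots,z_{k-1}$.
The crossing has fewer than $8LN$ edges, so fewer than $L/8$ of its subpaths
$\gamma_i$ have more than $64N$ edges. Thus $E_N(z)$ occurs for at least $L/8$
vertices $z$ of the self-avoiding path. At least $L/200$ of them are congruent
modulo $5\ZZ^2$, and events at congruent vertices are independent. Summing
over paths and sets of vertices, the probability that $0$ is short is at most
\[
 (2L+1)^2\,8^{L/4}\,2^{L/4}\,4^{-L}=(2L+1)^22^{-L}.
\]
For large $L$ this is at most $(LN)^{-6}$.
\end{proof}

\begin{prop}\label{prop-notmin}
$Q(\kap)<2-\alpha(\kap)$.
\end{prop}

\begin{proof}
Take $M$ from Lemma~\ref{lem-short}, and $\theta=1/(8M)$. Suppose $v\in V_n$
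is not short and $B(v,3M^{-n})\subset\DD$. Then the loops that cover vertices
of $\Sq(v,M^{-n})$ lie in $\DD$, so these vertices are far. Hence we get a
weight at $v$ by putting $\rho_v=\frac12$ at the free vertices and
$\rho_v=\theta$ at the others. Use the default weight elsewhere, and let $d$
be given by Lemma~\ref{lem-metric}.

For $x\in K$, \eqref{eq-near} shows that $W_{j+1}(x)\le(2/M)W_j(x)$ for all
$j$. Fix $r<1$. If $x\in K_r$, $j\ge j_0(r)$, and no vertex of
$V_j\cap\Sq(x,3M^{-j})$ is short, then in fact $W_{j+1}(x)\le W_j(x)/(8M)$.

For fixed $z$, the events that $V_j\cap\Sq(z,4M^{-j})$ contains a short vertex
are independent for different $j$, and have probability at most $81M^{-6}$.
The probability that, for some $z\in V_n\cap\Sq(0,2)$, this happens for at
least half of the levels $j<n$ is at most
\[
 25M^{2n}\,2^n\,(81M^{-6})^{n/2}=25(18/M)^n .
\]
By the Borel--Cantelli lemma, almost surely for all large $n$ and all
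$x\in K_r$,
\[
 W_n(x)\le(2/M)^n\,16^{j_0-n/2}=16^{j_0}(2M)^{-n}.
\]
So $d(x,x')\le C|x-x'|^\beta$ on $K_r$, where $\beta=\log(2M)/\log M>1$.
Therefore $\dimC K_r\le(2-\alpha(\kap))/\beta$ almost surely, and $\beta$
depends only on $\kap$.
\end{proof}

We can now collect our results.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Propositions~\ref{prop-below} and~\ref{prop-whole}, almost surely
$Q(\kap)\le\dimC U\le\dimC K\le Q(\kap)$ for every non-empty open
$U\subset K$. Parts (1) and (2) are in Proposition~\ref{prop-below}, and
part (3) is Proposition~\ref{prop-notmin}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-one} and~\ref{cor-embed}]
If $\kap<4$, then $1\le Q(4)<Q(\kap)<2-\alpha(\kap)$, which is
Corollary~\ref{cor-one}. For Corollary~\ref{cor-embed}, the conclusion of
Theorem~\ref{thm-main} holds almost surely for both carpets, whatever the
coupling. A quasi-symmetric embedding of a non-empty open subset of $K$ into
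$K'$ would then give $Q(\kap)\le Q(\kap')$, contrary to \eqref{eq-main}.
\end{proof}

\end{document}
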